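\documentclass{amsart}

\title[Shephard groups and restricted arrangements]{The $K(\pi,1)$ conjecture for Shephard groups and for restrictions of Coxeter arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\lc}{\mathrm{lc}}

\begin{document}

\begin{abstract}
A Shephard group is the quotient of an Artin group by prescribed powers of its standard generators. We prove an orbifold form of the $K(\pi,1)$ conjecture for every Shephard group: the natural orbifold extension of the hyperplane complement is covered by a contractible complex manifold, which is a classifying space for proper actions. We also prove that the restriction of an arbitrary Coxeter arrangement to a flat meeting the open Tits cone has aspherical complement. Each theorem contains the $K(\pi,1)$ conjecture for Artin groups as a special case.
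\end{abstract}

\maketitle

Fix a finite simplicial graph $\Gamma$ with vertex set $S$ and an integer $m(s,t)\ge2$ on each edge $\{s,t\}$. Write $A$ for the Artin group of $\Gamma$, in which each edge equates the two alternating words of length $m(s,t)$ in $s$ and $t$, and write $W$ for the Coxeter group. We also label the vertices, by numbers $p_s\in\{2,3,\dots,\infty\}$ with $p_s=p_t$ whenever $m(s,t)$ is odd. The associated \emph{Shephard group} is
\[
 G=A/\langle\!\langle\, s^{p_s} : p_s<\infty\,\rangle\!\rangle .
\]
Thus $G=A$ if all vertex labels are $\infty$, and $G=W$ if all are $2$. For $T\subseteq S$, the groups defined by the full subgraph on $T$ are denoted $A_T$, $W_T$ and $G_T$. We call $T$ \emph{spherical} if $W_T$ is finite. The group $G_T$ may still be infinite.

The group $W$ acts by reflections on a real vector space $V_\R$ of dimension $|S|$. Let $\mathcal T$ be the interior of the Tits cone, and put
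\[
 Z=\mathcal T+iV_\R,\qquad Y=Z/W .
\]
The complex hyperplanes fixed by the reflections are the \emph{mirrors}. The stabilizer of a point of $Z$ is conjugate to $W_T$ for some spherical $T$, and we say that the point has \emph{type} $T$. The points of type $\varnothing$ form an open set $N(W)\subseteq Y$, whose fundamental group is $A$ \cite{vdL}. The $K(\pi,1)$ conjecture asserts that $N(W)$ is aspherical. It has been proved
\begin{enumerate}
\item in spherical type \cite{Del}, in dimension $2$ and in FC type \cite{CD}, and in affine type \cite{PS};
\item by Goldman \cite{Gol}, extending work of Juh\'asz \cite{Juh}, for graphs assembled from subgraphs that satisfy the conjecture by edges of label at least $4$, smaller labels being allowed on isolated connecting edges;
\item for large further classes by Huang, Przytycki and Hoda \cite{HP,Hua,HH}; and
\item for every $\Gamma$, in a recent preprint of OpenAI \cite{OAI}.
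\end{enumerate}

After (4), no hypothesis on the edge labels remains to be removed from Goldman's theorem. We strengthen its conclusion instead, for all $\Gamma$ and in two ways. Both concern the points of $Y$ that $N(W)$ leaves out.

Let $M^\circ\to N(W)$ be the covering with deck group $G$, and let $\hat M\to Y$ be its completion to a branched covering (see Section \ref{sec:cover}). It is branched to order $p_s$ over the image of the mirror of $s$. Let $M\subseteq\hat M$ be the set of points with finite stabilizer.

\begin{theorem}\label{thm:A}
For every $\Gamma$ and all vertex labels, $M$ is a contractible complex manifold on which $G$ acts properly, and the fixed set $M^\Lambda$ of every finite subgroup $\Lambda\le G$ is contractible. The quotient $M/G$ consists of the points of $Y$ whose type $T$ has $G_T$ finite.
\end{theorem}

So the orbifold $M/G$ is aspherical, and $M$ is a classifying space for proper $G$-actions. When $G=A$, the space $M$ is the universal cover of $N(W)$. Our second theorem says that the other strata of $Y$ are aspherical as well.

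\begin{theorem}\label{thm:B}
For every $\Gamma$ and every spherical $T\subseteq S$, let $L_T\subseteq V_\R\otimes\C$ be the fixed space of $W_T$. Then the complement in $Z\cap L_T$ of the mirrors not containing $L_T$ is aspherical.
\end{theorem}

\begin{corollary}\label{cor:C}
Every finite subgroup of a Shephard group $G$ is conjugate into a finite standard subgroup $G_T$, and $H^*(G;\mathbb Q)\cong H^*(M/G;\mathbb Q)$.
\end{corollary}

The case $G=A$ of Theorem \ref{thm:A} and the case $T=\varnothing$ of Theorem \ref{thm:B} are the theorem of \cite{OAI}, which we do not use. The remaining cases are not formal consequences of it. For instance, a restriction of an aspherical arrangement need not be aspherical \cite{AMR}. Theorem \ref{thm:B} follows from Deligne's theorem \cite{Del} when $W$ is finite; for infinite $W$ the restricted arrangements are the Tits cone intersections of Iyama and Wemyss \cite{IW}. Theorem \ref{thm:A} is clear for $G=W$ and classical for finite $G$ \cite{OS}. For special labels on spherical graphs it is closely related to the ball quotients of Couwenberg, Heckman and Looijenga \cite{CHL}. Goldman \cite{GolS,Gol2} has constructed $\CAT(0)$ complexes for several classes of Shephard groups.

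As an example, take the braid group on $d$ strands modulo the $p$-th powers of its generators. By Coxeter \cite{Cox}, this group is finite exactly when $1/d+1/p>1/2$. Here $M/G$ is the space of monic polynomials of degree $d$ whose roots sum to zero and have multiplicities $j$ with $1/j+1/p>1/2$. Theorem \ref{thm:A} says that this space, with order $p$ along the discriminant, is an aspherical orbifold for all $d$ and $p$.

Like Goldman, we obtain contractibility from a $\CAT(0)$ complex in the manner of Charney and Davis \cite{CD}, and the work lies in the links. Our links have arbitrary dimension, and we need them to be $\CAT(1)$ and, when their group is infinite, contractible. For $G=A$, the curvature statements we use are those conjectured by Charney and Davis \cite{CD} and by Allcock \cite{All}; see also \cite{PP}. Curvature alone does not suffice: Allcock's deduction of asphericity takes the contractibility of the links from Deligne's theorem, which is not available when $p_s<\infty$.

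We get both properties from one deformation. Section \ref{sec:cover} sets up the completions and states the result on links. In Section \ref{sec:dunkl} we show that the flat Dunkl metrics of \cite{CHL} can be identified with one another so that lengths decrease as the cone angles close up. In Section \ref{sec:links} we follow a link along this deformation until it either becomes a round sphere or collapses, and we carry the $\CAT(1)$ condition back. This continuity argument is modelled on Klingenberg's long homotopy lemma, in the form given to it by Bowditch \cite{Bow}. Section \ref{sec:kpi1} proves the theorems.

The method needs the reflection groups. We do not settle whether Deligne's theorem extends to every locally finite simplicial arrangement in a convex cone.

\section{The completed cover}\label{sec:cover}

Throughout, a contractible space is one that is nonempty and has trivial homotopy groups. For manifolds this is the usual notion.

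\subsection{Definition of the completion}

We use Fox's completion \cite{Fox}. A point of $\hat M$ over $y\in Y$ is a compatible choice, for each open neighborhood $U$ of $y$, of a component of the preimage of $U\cap N(W)$ in $M^\circ$. The points choosing a given component form a basic open set. The group $G$ acts on $\hat M$ with quotient $Y$. The local fundamental group of $N(W)$ at a point of type $T$ is $A_T$, so the fiber over that point is $G$ modulo the image of $G_T$.

The local models are as follows. Let $W$ be a finite real reflection group, acting unitarily on a complexified vector space $V$, with a $W$-invariant label $p_H\in\{2,\dots,\infty\}$ on each mirror $H$. Let $V^\circ$ be the complement of the mirrors, and let $G(W)$ be the quotient of $\pi_1(V^\circ/W)$ by the $p_H$-th powers of the meridians. Let $X(W)$ be the metric completion of the $G(W)$-cover of $V^\circ/W$. It is a Euclidean cone, and as a space it is the Fox completion over $V/W$.

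For $z\in V$ with stabilizer $W_z$ there is a homomorphism $G(W_z)\to G(W)$. It is injective exactly when $X(W)$, near a point over $z$, is naturally isometric to $X(W_z)$ near its apex. If this holds for all $z$, we say that \emph{local groups inject}.

A \emph{symmetry} is a unitary map of $V$ that preserves the labeled mirrors. Let $\Aut X(W)$ be the group of isometries of $X(W)$ lying over symmetries. It contains $G(W)$, and the lift of the scalar flow $z\mapsto e^{i\theta}z$ is central in it.

\begin{lemma}\label{lem:reduce}
Let $W'\le W$ be generated by the reflections with label at least $3$. Then $X(W)=X(W')$, and $G(W')$ has finite index in $G(W)$. Hence
\[
 X(W)=\C^m\times X(W_1)\times\dots\times X(W_r),
\]
where each $W_i$ is an irreducible reflection group with all labels at least $3$, and $\Aut X(W)$ permutes the factors $X(W_i)$. Local groups inject for $W$ if they do for every $W_i$.
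\end{lemma}

\begin{proof}
There is a character of $W$ whose value on a reflection is $-1$ if the label is $2$, and $1$ otherwise. It is trivial on $W'$, so the mirrors of $W'$ are exactly those with label at least $3$. Let $V'$ be their complement.

The fundamental group of the orbifold $V'/W$ is $\pi_1(V^\circ/W)$ modulo the squares of the meridians with label $2$. The manifold $V'/W'$ is a finite orbifold cover of $V'/W$, and its meridians are the conjugates of the remaining meridians. So the $G(W)$-cover of $V'/W$ is the $G(W')$-cover of $V'/W'$. Deleting the mirrors with label $2$, which have real codimension $2$, does not change the completion. The same argument applies to each $W_z$, and $(W_z)'=(W')_z$. This gives the last assertion.
\end{proof}

\subsection{The links}

The next two sections prove the following.

\begin{thm}\label{thm:local}
Let $W$ be a finite reflection group acting irreducibly on $V=\C^n$, with all labels at least $3$. Put $X=X(W)$, let $\Sigma$ be the link of its apex, and set
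\[
 k=k(W)=\frac1n\sum_H\Bigl(1-\frac2{p_H}\Bigr).
\]
\begin{enumerate}
\item Local groups inject, and $X$ is $\CAT(0)$.
\item If $k<1$, then $G(W)$ is finite. There is a homeomorphism $X\to\C^n$, holomorphic over $V^\circ/W$, under which $\Aut X$ acts linearly.
\item If $k\ge1$, then $G(W)$ is infinite. For every subgroup $\Lambda\le\Aut X$, the fixed set $\Sigma^\Lambda$ is either empty, or contractible and noncompact. It is nonempty if $\Lambda$ is finite.
\end{enumerate}
\end{thm}

\section{The Dunkl metrics}\label{sec:dunkl}

In this section and the next, $W$ is as in Theorem \ref{thm:local}. The letter $C$ denotes positive constants.

\subsection{Definition of the metrics}

Let $\alpha_H$ be a linear form with kernel $H$, and let $\pi_H$ be the orthogonal projection onto $H^\perp$. By Schur's lemma, the operators $P_H=k^{-1}(1-2/p_H)\pi_H$ sum to the identity. For $\lambda\in[0,1]$ and a vector $v$ at $z\in V^\circ$, put
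\[
 \Omega_v=\sum_H\frac{\alpha_H(v)}{\alpha_H(z)}P_H,\qquad \nabla^\lambda_v=\partial_v-\lambda\Omega_v .
\]
Let $E(z)=z$ be the Euler field. We write $\beta=1-\lambda$ and, for $\lambda<1$, $e=E/\beta$. Then
\[
 \Omega_vx=\Omega_xv,\qquad \Omega_vE=v,\qquad \nabla^\lambda_ve=v .
\]

\begin{thm}[{\cite[\S\S2--3]{CHL}}]\label{thm:chl}
The connections $\nabla^\lambda$ are flat and torsion free. If $n\ge2$, there is a real analytic family $g_\lambda$, $0\le\lambda\le1$, of $\nabla^\lambda$-parallel Hermitian forms on $TV^\circ$ in which $g_0$ is the given form, $g_\lambda$ is positive definite for $\lambda<1$, and $g_1$ is positive semidefinite with kernel $\C E$.
\end{thm}

For $n=1$ we take $g_\lambda=|z|^{-2\lambda}g_0$. Hermitian forms are linear in the first variable. We write $|x|_\lambda$ for the $g_\lambda$-norm and $|x|=|x|_0$, and we drop the subscript of $g_\lambda$ when it is clear.

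For $\lambda<1$ the metric $g_\lambda$ is flat, and $e$ is the position vector in its affine coordinates. So $\rho_\lambda=g_\lambda(e,e)$ is a K\"ahler potential, $(V^\circ,g_\lambda)$ is the Euclidean cone over $\{\rho_\lambda=1\}$, and $z\mapsto cz$ multiplies lengths by $|c|^\beta$.

\subsection{An inequality}

\begin{prop}\label{prop:key}
For $0<\lambda<1$, every $\nabla^\lambda$-parallel Hermitian form is a multiple of $g_\lambda$. For $0\le\lambda<1$ and every tangent vector $v$,
\[
 |g_\lambda(\Omega_vv,E)|\le g_\lambda(v,v).
\]
\end{prop}

The first statement shows that the compact group of symmetries preserves $g_\lambda$, and by continuity this holds for all $\lambda\in[0,1]$.

The proposition is clear for $n=1$, so let $n\ge2$. By continuity we may assume that $\lambda>0$, and that the line $t\mapsto z+tv$ meets the $N$ mirrors at distinct points $t_1,\dots,t_N\in\C$. Write $P_j=\langle\cdot,a_j\rangle a_j$. Since $\sum P_j=1$, the map $x\mapsto(\langle x,a_j\rangle)_j$ embeds $V$ isometrically in $\C^N$, and $a_j$ is the projection to $V$ of the basis vector $\varepsilon_j$. Irreducibility gives $0<|a_j|<1$. So no $\varepsilon_j$ lies in $V$ or in $V^\perp$.

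Let $D_t$ be the diagonal matrix with entries $1/(t-t_j)$. For a subspace $U\subseteq\C^N$, let $q_U$ be the orthogonal projection onto $U$. For $-1<\sigma<1$, call a family $h_t$ ($t\ne t_j$) of positive definite Hermitian forms on $U$ \emph{$\sigma$-flat} if
\[
 \partial_th_t(x,y)=-\sigma\,h_t(q_UD_tx,y)\qquad(x,y\in U).
\]
Along our line $\Omega_v=q_VD_t$, so $g$ restricts to a $\lambda$-flat family $g_t$ on $V$.

A $\sigma$-flat family is constant on solutions of $f'=\sigma q_UD_tf$. This system has nonresonant regular singularities, so it has fundamental solutions of the form
\begin{equation}\label{eq:fuchs}
 (1+O(t-t_j))\,(t-t_j)^{\sigma Q_j}\ \text{ near }t_j,\qquad (1+O(1/t))\,t^\sigma\ \text{ near }\infty,
\end{equation}
where $Q_j=\langle\cdot,q_U\varepsilon_j\rangle q_U\varepsilon_j$. The next lemma is a Hermitian version of Katz's middle convolution \cite{Katz}. Integrals over $\C$ are taken with respect to area.

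\begin{lemma}\label{lem:transform}
Suppose no $\varepsilon_j$ lies in $U$, and put $q=q_{U^\perp}$. If $h$ is a $(-\lambda)$-flat family on $U^\perp$, then
\[
 \hat h_t(x,y)=\int_\C|t-\tau|^{-2\lambda}\,h_\tau(qD_\tau x,qD_\tau y)\,d^2\tau
\]
is a $\lambda$-flat family on $U$.
\end{lemma}

\begin{proof}
Let $y\in U$ and $\eta(\tau)=qD_\tau y$. By \eqref{eq:fuchs}, near $t_j$ the form $h$ is bounded and $|\eta|_h=O(|\tau-t_j|^{\delta-1})$, where $\delta=\lambda|q\varepsilon_j|^2>0$. Near $\infty$ we have $h=O(|\tau|^{2\lambda})$, and $\eta=O(|\tau|^{-2})$ because $qy=0$. So the integral converges. The residue of $\eta$ at $t_j$ is $y_jq\varepsilon_j$, so $\hat h$ is positive definite. Differentiating gives a principal value integral,
\begin{equation}\label{eq:deriv}
 \partial_t\hat h_t(x,y)=-\lambda\int_\C\frac{|t-\tau|^{-2\lambda}}{t-\tau}\,h_\tau(qD_\tau x,\eta)\,d^2\tau .
\end{equation}

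Put $u=D_tx$. From $D_\tau-D_t=(t-\tau)D_\tau D_t$ and $q_Uu=u-qu$ we get
\[
 qD_\tau q_Uu=\frac{qD_\tau x}{t-\tau}-\Bigl(\frac{qu}{t-\tau}+qD_\tau qu\Bigr).
\]
Since $h$ is $(-\lambda)$-flat and $\eta$ is holomorphic,
\[
 \partial_\tau\bigl(|t-\tau|^{-2\lambda}h_\tau(qu,\eta)\bigr)
 =\lambda|t-\tau|^{-2\lambda}\,h_\tau\Bigl(\frac{qu}{t-\tau}+qD_\tau qu,\ \eta\Bigr).
\]
The left side has integral zero by Stokes' theorem. Indeed, the boundary terms on circles of radius $r$ are $O(r^\delta)$ at $t_j$, $O(r^{2-2\lambda})$ at $t$, and $O(1/r)$ at $\infty$. Comparing with \eqref{eq:deriv}, we find $\lambda\hat h_t(q_UD_tx,y)=-\partial_t\hat h_t(x,y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Any Hermitian form that is parallel along the line equals $g_t(K_t\cdot,\cdot)$, where $K$ is holomorphic and $K'=\lambda[\Omega_v,K]$. By \eqref{eq:fuchs}, $K=O(|t-t_j|^{-\lambda})$ at $t_j$ and $K$ is bounded at $\infty$. So $K$ is constant. It then commutes with every $P_j$, hence with $W$, and is scalar. This proves the first statement.

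The bilinear form $\sum x_jy_j$ identifies the dual of $U$ with the conjugate subspace $\overline U$, and the dual of a $\sigma$-flat family on $U$ is $(-\sigma)$-flat on $\overline U$. Dualize $g_t$, apply Lemma \ref{lem:transform}, and dualize again. The result is a $(-\lambda)$-flat family $h$ on $V^\perp$. Then $\hat h$ is $\lambda$-flat on $V$, so after scaling $h$ by a positive constant we have $g_t=\hat h_t$.

Let $q=q_{V^\perp}$ and $f(\tau)=h_\tau(qD_\tau v,qD_\tau v)\ge0$. The $j$-th coordinate of $z+\tau v$ is $(\tau-t_j)v_j$, so $D_\tau(z+\tau v)=v$. Hence $qD_\tau(z+tv)=(t-\tau)\,qD_\tau v$. Applying \eqref{eq:deriv} with $x=v$ and $y=z+tv=E$ gives
\[
 g_t(\Omega_vv,E)=\int_\C|t-\tau|^{-2\lambda}\,\frac{\overline{t-\tau}}{t-\tau}\,f(\tau)\,d^2\tau .
\]
On the other hand, $g_t(v,v)=\int_\C|t-\tau|^{-2\lambda}f(\tau)\,d^2\tau$. The inequality follows.
\end{proof}

\subsection{The local product structure}

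Fix $z_0\ne0$. Write $W_{z_0}=W_1\times\dots\times W_r$ with irreducible factors, and correspondingly $V=L\oplus V_1\oplus\dots\oplus V_r$, where $L\ni z_0$ is the fixed space. The operator $K=\sum_{H\ni z_0}P_H$ vanishes on $L$, and on $V_i$ it is the scalar
\[
 \kappa_i=k(W_i)/k .
\]
We have $\kappa_i<1$, since otherwise $V_i$ would lie in all the remaining mirrors and be $W$-invariant.

We use a superscript $i$ for the objects attached to $W_i$ at the parameter $\lambda\kappa_i$. Let $\hat\nabla$ be the product of the trivial connection on $L$ with the connections $\nabla^i$. Then $\nabla^\lambda-\hat\nabla$ is holomorphic near $z_0$. Product charts of the following kind appear in \cite{CHL,dBP}. We give a proof because we need uniformity in $\lambda$.

\begin{lemma}\label{lem:chart}
On a neighborhood of $z_0$ there are holomorphic charts $\varphi_\lambda$, analytic in $\lambda\in[0,1]$, with $\varphi_\lambda(z_0)=0$ and $d\varphi_\lambda(z_0)=1$. They commute with $W_{z_0}$, preserve each mirror through $z_0$, and take $\nabla^\lambda$ to $\hat\nabla$. In the coordinates $y=\varphi_\lambda(z)=(y_0,\dots,y_r)$,
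\[
 g_\lambda=h_\lambda\oplus c_1g^1\oplus\dots\oplus c_rg^r,\qquad e=(y_0+z_0/\beta,\ e^1,\dots,e^r),
\]
where $h_\lambda$ is a constant form on $L$ and the $c_i(\lambda)$ are constants. If $n\ge2$, then $c_i(1)>0$ and $\ker h_1=\C z_0$.
\end{lemma}

\begin{proof}
We first find a holomorphic endomorphism field $J$ and vector field $\xi$ near $z_0$ with
\[
 \nabla J=0,\qquad\nabla\xi=J,\qquad J(z_0)=1-\lambda K,\qquad \xi(z_0)=0 .
\]
For $u=(J,\xi)$ this is a flat system $du=\Theta u$. The polar part of $\Theta$ is $\sum_{H\ni z_0}\Theta_H\,d\log\alpha_H$, where $\Theta_H(J,\xi)=(\lambda[P_H,J],\lambda P_H\xi)$. Each $\Theta_H$ kills $u(z_0)$, and the eigenvalues of $\sum\Theta_H$ are real and less than $1$. So the restriction of the system to rays from $z_0$ has a unique power series solution. It converges, as for any regular singular equation, and it is analytic in $\lambda$.

The form $\omega=du-\Theta u$ vanishes on the radial field $R$ at $z_0$, so flatness gives $\mathcal L_R\omega=\Theta(R)\omega$. The homogeneous terms of $\omega$ have degree at least $1$, and the bound on the eigenvalues forces the lowest of them to vanish. Hence $\omega=0$.

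The linear part of $\xi$ is $z-z_0$. By Poincar\'e's theorem there is a unique chart $\varphi$, tangent to the identity, that takes $\xi$ to the Euler field. Uniqueness makes it equivariant. Since $\nabla\nabla\xi=0$, the flow of $\xi$ preserves $\nabla$. Thus $\varphi_*\nabla$ is invariant under dilations and equals its own scaling limit, which is $\hat\nabla$. For $\lambda>0$ the mirrors are the poles of the connection, so they are preserved. For $\lambda=0$ the chart is a translation.

Let $\lambda>0$. Rotating $y_i$ once has holonomy $e^{2\pi i\lambda\kappa_i}\ne1$ on $V_i$ and trivial holonomy on the other summands. So the summands are orthogonal for $\varphi_*g$, and Proposition \ref{prop:key} identifies the blocks. The case $\lambda=0$ follows by continuity. The field $\varphi_*e-(y_0,e^1,\dots,e^r)$ is parallel and holomorphic, hence constant, and its value at $0$ is $z_0/\beta$. Multiplying by $\beta$ and letting $\lambda\to1$ gives $\varphi_*E=z_0$ at $\lambda=1$. Theorem \ref{thm:chl} now gives the last statement.
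\end{proof}

By induction on $n$, the lemma shows that for $\lambda<1$ the completion of $(V^\circ,g_\lambda)$ is $V$ with its usual topology. Near $z_0$ it is a metric product, and the distance $d_\lambda(z,z')$ is continuous in $(\lambda,z,z')$. In particular, $\rho_\lambda=d_\lambda(0,\cdot)^2$ is continuous on $V$.

\begin{lemma}\label{lem:norm}
Let $\lambda$ range over a compact subset of $[0,1)$. At points of $V^\circ$ with $|z|\le1$,
\[
 |x|\le C|x|_\lambda\qquad\text{and}\qquad |x|_\lambda\le C\max_H\frac{|\alpha_H(x)|}{|\alpha_H|_\lambda},
\]
where $|\alpha_H|_\lambda$ is the dual norm at $z$.
\end{lemma}

\begin{proof}
We use induction on $n$. By homogeneity and compactness it suffices to work near a point $z_0\ne0$. There the first estimate follows from Lemma \ref{lem:chart}. It implies that holomorphic $1$-forms near $z_0$, including all the $\alpha_H$, have bounded dual norm.

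Let $\alpha=\alpha_H$ for a mirror $H$ of $W_i$, and write $\alpha\circ\varphi=e^f\alpha$ with $f$ holomorphic. Then $d(\alpha\circ\varphi)=e^f(\alpha+\alpha(z)\,df)$, and
\[
 |\alpha(z)|\le C|\alpha(y)|\le C\,|d(\alpha\circ\varphi)|_\lambda\,|y_i|_{g^i}.
\]
The last factor is the length of the Euler vector of $V_i$, which tends to $0$ as $z\to z_0$. So the unit covectors along $\alpha$ and $d(\alpha\circ\varphi)$ agree up to a phase and an error $o(1)$.

Let $\nu$ be the maximum in the statement. By induction, the $V_i$-component of $d\varphi(x)$ has norm at most $C\nu+o(1)|x|_\lambda$. The $L$-component has norm at most $C|x|\le C\max|\alpha_H(x)|\le C\nu$. The second estimate follows.
\end{proof}

On vectors orthogonal to $e$, we can now gain a factor $\beta$ in Proposition \ref{prop:key}.

\begin{prop}\label{prop:end}
There is a constant $C$ such that, for all $\lambda<1$ close to $1$ and all $v$ with $g_\lambda(v,e)=0$, we have $|g_\lambda(\Omega_vv,e)|\le Cg_\lambda(v,v)$.
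\end{prop}

\begin{proof}
We may assume $n\ge2$ and work near a point $z_0\ne0$. The parameters $\lambda\kappa_i$ stay in a compact subset of $[0,1)$. Since $h_1(\cdot,z_0)=0$, the linear form $l_\lambda=h_\lambda(\cdot,z_0)/\beta$ is analytic up to $\lambda=1$. By Lemma \ref{lem:chart},
\[
 \rho_\lambda=l_\lambda(z_0)/\beta+2\re l_\lambda(y_0)+h_\lambda(y_0,y_0)+\sum c_i\rho^i(y_i).
\]
So $\beta\rho_\lambda$ tends to a locally constant function on $V\setminus\{0\}$, with value $l_1(z_0)\ge0$. If this value were $0$, then $\rho_\lambda$ would converge locally uniformly to a $\C^*$-invariant plurisubharmonic function. Such a function is constant, which contradicts $g_1\ne0$. Hence $l_1(z_0)>0$.

Let $x=d\varphi(v)$, and write $x_0=az_0+x_0^\perp$ with $x_0^\perp$ orthogonal to $z_0$. The condition $g(v,e)=0$ reads
\[
 l_\lambda(x_0)+h_\lambda(x_0,y_0)+\sum c_ig^i(x_i,e^i)=0 .
\]
For $z$ near $z_0$ and $\lambda$ near $1$ it gives $|a|\le C(|x_0^\perp|+\sum|x_i|_{g^i})$. The form $h_1$ is definite on $z_0^\perp$, so with Lemma \ref{lem:norm} we obtain
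\begin{equation}\label{eq:lower}
 |v|^2+\sum|x_i|_{g^i}^2\le Cg_\lambda(v,v).
\end{equation}

Put $x'=d^2\varphi(v,v)$. For the constant field $v$ we have $\nabla_vv=-\lambda\Omega_vv$. Computing $\nabla_vv$ in the chart gives
\[
 \lambda\,g(\Omega_vv,e)=\lambda\sum c_i\kappa_i\,g^i(\Omega^i_{x_i}x_i,e^i)-l_\lambda(x_0')-h_\lambda(x_0',y_0)-\sum c_i\,g^i(x_i',e^i).
\]
The first sum is $O(\sum|x_i|^2_{g^i})$ by Proposition \ref{prop:key}, and the next two terms are $O(|v|^2)$. For the last sum, differentiate $\alpha\circ\varphi=e^f\alpha$ twice. For every mirror $\ker\alpha$ through $z_0$ this gives
\[
 |\alpha(x')|\le C|v|\bigl(|\alpha(x)|+|v|\,|\alpha(y)|\bigr).
\]
Lemma \ref{lem:norm} then gives $|x_i'|_{g^i}\le C|v|(|x_i|_{g^i}+|v|\,|y_i|_{g^i})$. Since $|y_i|_{g^i}$ and $|e^i|_{g^i}$ are bounded, \eqref{eq:lower} finishes the proof.
\end{proof}

\subsection{A contracting isotopy}

\begin{prop}\label{prop:flow}
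There is a smooth isotopy $\psi_\lambda$ of $V^\circ$, $0\le\lambda<1$, with $\psi_0=\mathrm{id}$ and $\rho_\lambda\circ\psi_\lambda=\rho_0$, that commutes with all symmetries. The norms $\|v\|_\lambda=|d\psi_\lambda v|_\lambda$ satisfy
\[
 \frac{1-\mu}{1-\lambda}\,\|v\|_\lambda\le\|v\|_\mu\le\|v\|_\lambda\qquad(\lambda\le\mu).
\]
If $v$ is tangent to the unit sphere, then $\|v\|_\lambda\le C(1-\lambda)^{1/4}|v|$.
\end{prop}

\begin{proof}
A dot denotes the derivative in $\lambda$. Define a self-adjoint operator $B$ by $\dot g=g(B\cdot,\cdot)$. Differentiating $\nabla^\lambda g_\lambda=0$ gives $\nabla_vB=-\Omega_v-\Omega_v^*$. Consider the time-dependent vector field
\[
 \zeta=-\tfrac12Be-e/\beta ,
\]
which is invariant under symmetries. Since $\dot e=e/\beta$,
\[
 \dot\rho+d\rho(\zeta)=g(Be,e)+2\rho/\beta+2\re g(\zeta,e)=0 .
\]
Moreover $\nabla_v\zeta=-\frac12Bv-\frac1{2\beta}v+\frac12\Omega_v^*e$, so
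\begin{equation}\label{eq:rate}
 (\dot g+\mathcal L_\zeta g)(v,v)=-\frac1\beta\Bigl(g(v,v)-\re g(\Omega_vv,E)\Bigr).
\end{equation}
By Proposition \ref{prop:key}, the right side lies between $-2g(v,v)/\beta$ and $0$. So wherever the flow $\psi_\lambda$ of $\zeta$ exists, it preserves $\rho$ and satisfies the two-sided bound.

Next let $v$ be tangent to $\{\rho_\lambda=1\}$, and write $v=v'+a\,ie$ with $a\in\R$ and $g(v',e)=0$. Then $g(\Omega_vv,E)=\beta g(\Omega_{v'}v',e)-a^2$. By Proposition \ref{prop:end}, for $\lambda$ near $1$ the right side of \eqref{eq:rate} is at most $-g(v,v)/(2\beta)$. Integrating gives the last estimate.

It remains to show that trajectories exist for all $\lambda\in[0,1)$, forwards and backwards. We use induction on $n$. Once the proposition holds for a group, the link of the origin in $(V,d_\lambda)$ has diameter less than $\pi$ for $\lambda>0$. Indeed, $\psi_\lambda$ extends to a $1$-Lipschitz surjection onto this link from the round sphere, and it takes antipodal points to the ends of half a scalar orbit, which has length $\pi\beta$. So no shortest path passes through the apex of one of the factors $V_i$ in Lemma \ref{lem:chart}. It follows that, for $\lambda>0$, a shortest path in $(V,d_\lambda)$ between points of $V^\circ$ either lies in $V^\circ$ or passes through $0$.

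Let $z(\lambda)$ be a trajectory and $w\in W$ a reflection. Then $wz(\lambda)$ is also a trajectory, and the continuous function
\[
 D(\lambda)=d_\lambda(z(\lambda),wz(\lambda))
\]
is positive and at most the constant $2\sqrt\rho$. Fix $\lambda>0$. We claim that $D(\mu)\le D(\lambda)$ for $\mu$ slightly larger than $\lambda$, and that $D(\mu)/(1-\mu)\le D(\lambda)/(1-\lambda)$ for $\mu$ slightly smaller. This is trivial if $D(\lambda)=2\sqrt\rho$. Otherwise a shortest path lies in $V^\circ$, and we let it flow for a short time.

By continuity, $D$ is nonincreasing and $D/\beta$ is nondecreasing. So while $\lambda$ stays in a compact subset of $[0,1)$, the trajectory cannot accumulate on the mirror of $w$. As $\rho$ is constant along it, it stays in a compact subset of $V^\circ$.
\end{proof}

\section{Links}\label{sec:links}

We now prove Theorem \ref{thm:local}. Call a loop \emph{$\ell$-contractible} if it is null-homotopic through loops of length at most $\ell$. The following lemma is due to Bowditch \cite{Bow} for compact spaces.

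\begin{lemma}\label{lem:short}
Let $\Sigma$ be a complete length space in which all balls of some fixed radius are $\CAT(1)$.
\begin{enumerate}
\item If a loop of length $\ell$ is $\ell'$-contractible for some $\ell'<2\pi$, then it is $\ell$-contractible.
\item If every loop of length less than $2\pi$ is $\ell'$-contractible for some $\ell'<2\pi$, then $\Sigma$ is $\CAT(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (2) is the Hadamard--Cartan theorem for positive curvature bounds in \cite{AKP}. For (1) we use the patchwork along a geodesic from the same source: when the endpoints of a local geodesic of length less than $\pi$ move, the local geodesic deforms in a unique and Lipschitz way, and its length changes by at most their displacement.

Thus a path $\alpha\colon[0,1]\to\Sigma$ of length less than $\pi$ determines a continuous family of local geodesics $c_t$ from $\alpha(0)$ to $\alpha(t)$, with $c_0$ constant and $c_t$ no longer than $\alpha|_{[0,t]}$. The local geodesic $\bar\alpha=c_1$ depends continuously on $\alpha$. The concatenations of $c_t$ with $\alpha|_{[t,1]}$ deform $\alpha$ to $\bar\alpha$ through paths no longer than $\alpha$.

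Take a null-homotopy through loops of length at most $\ell'$. Replace each loop by an inscribed geodesic polygon with a fixed large number of sides, so that arclength varies continuously. The given loop deforms to its polygon without gaining length. Cut each polygon into two paths $\alpha,\alpha'$ of equal length with the same endpoints. The condition $\bar\alpha=\bar\alpha'$ is open and closed along the homotopy, and it holds for the constant loop. So it holds for the first polygon, which is therefore $\ell$-contractible.
\end{proof}

Call $\lambda\in[0,1)$ \emph{admissible} if $\lambda\le k$. Let $X_\lambda$ be the completion of the $G(W)$-cover of $(V^\circ/W,g_\lambda)$. It is the Euclidean cone over its link $\Sigma_\lambda$. All the $X_\lambda$ have the same underlying space, the Fox completion, and $X_0=X$. We prove Theorem \ref{thm:local} by induction on $n$, together with the following statement:
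\begin{enumerate}
\item[$(*)$] $X_\lambda$ is $\CAT(0)$ for all admissible $\lambda$, and $X_k$ is a Euclidean space if $k<1$.
\end{enumerate}

If $n=1$, then $k=1-2/p$ and $X_\lambda$ is a cone of angle $p\pi(1-\lambda)$. This angle is at least $2\pi$, with equality when $\lambda=k$. If $p=\infty$, then $\Sigma$ is a line on which $\Aut X$ acts by translations. All the claims are clear in this case, so let $n\ge2$.

Fix $z_0\ne0$ and use the notation of Lemma \ref{lem:chart}. If $\lambda\le\min(k,1)$, then $\lambda\kappa_i$ is admissible for $W_i$, and it equals $k(W_i)$ when $\lambda=k$. So by induction the cone
\[
 X'_\lambda=X(W_1)_{\lambda\kappa_1}\times\dots\times X(W_r)_{\lambda\kappa_r},
\]
with factors scaled by $\sqrt{c_i}$, is $\CAT(0)$, and it is Euclidean when $\lambda=k$. The group $G(W_{z_0})$ acts faithfully on it.

\subsection{Step 1: Local groups inject}

Suppose first that $k<1$. The holonomy of $g_k$ on $V^\circ/W$ takes the meridian of $H$ to a rotation of order $p_H$, so it factors through $G(W)$. Its restriction to $G(W_{z_0})$ is the linear action on the Euclidean space $L\times X'_k$, which is faithful.

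Now suppose that $k\ge1$, and take $\lambda=1$. The form $g_1$ descends to a flat metric on the orbifold $P^\circ=\mathbb P(V^\circ)/W$, which is dense in the compact space $P=\mathbb P(V)/W$. Let $U(z_0)$ be a small ball about the apex of the $\CAT(0)$ cone $(L/\C z_0)\times X'_1$. By Lemma \ref{lem:chart}, a neighborhood of the image of $z_0$ in $P$ is the quotient of $U(z_0)$ by a group of isometries. This group consists of the lifts of the elements of $W$ preserving the line $\C z_0$, and it contains $G(W_{z_0})$.

These charts are compatible. Indeed, local groups inject for the $W_i$, so near each of its points $U(z_0)$ is isomorphic over $P$ to the chart centered at that point. Hence the germs of isometries between charts that commute with the projections to $P$ form a connected groupoid of local isometries. On each chart it is the groupoid of the group action just described, so it is Hausdorff. Its orbit space is $P$, so it is complete.

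A connected, Hausdorff, complete groupoid of local isometries with nonpositive curvature is developable \cite[III.$\mathcal G$.2.15]{BH}. So the isotropy groups inject into the fundamental group $\Pi$ of the groupoid. The map $V^\circ/W\to P^\circ$ induces a homomorphism $\pi_1(V^\circ/W)\to\Pi$ that kills the $p_H$-th powers of the meridians. The resulting map $G(W)\to\Pi$ restricts on $G(W_{z_0})$ to its inclusion in an isotropy group. So $G(W_{z_0})\to G(W)$ is injective.

\subsection{Step 2: The metrics on the link}

Let $\lambda$ be admissible. By Step 1 and Lemma \ref{lem:chart}, $X_\lambda$ is isometric to $L\times X'_\lambda$ near each point over $z_0$. So $X_\lambda$ is locally $\CAT(0)$ away from its apex, and $\Sigma_\lambda$ is locally $\CAT(1)$ \cite[II.3.14]{BH}. As $G(W)$ acts cocompactly on $\Sigma_\lambda$, all balls of some fixed radius are $\CAT(1)$.

Every loop in $\Sigma_\lambda$ can be pushed into the unbranched part. The fundamental group of that part is generated by conjugates of $p_H$-th powers of meridians, and these contract in $\Sigma_\lambda$. So $\Sigma_\lambda$ is simply connected.

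If $k<1$, then $\Sigma_k$ is a complete, simply connected manifold of curvature $1$ and dimension $2n-1\ge3$. It is therefore the round sphere, and $X_k$ is $\C^n$ with $\Aut X$ acting linearly. The orbits of $G(W)$ are discrete and some are free, so $G(W)$ is finite. This proves Theorem \ref{thm:local}(2).

For every $k$, the isotopy of Proposition \ref{prop:flow} lifts and extends to $\Aut X$-equivariant identifications $\Sigma\cong\Sigma_\lambda$. We obtain metrics $\delta_\lambda$ on the single space $\Sigma$, with
\begin{equation}\label{eq:metrics}
 \frac{1-\mu}{1-\lambda}\,\delta_\lambda\le\delta_\mu\le\delta_\lambda\quad(\lambda\le\mu),\qquad \delta_\lambda\le C(1-\lambda)^{1/4}\delta_0 .
\end{equation}

\subsection{Step 3: The link is \texorpdfstring{$\CAT(1)$}{CAT(1)}}

Fix an admissible $\lambda_0$ and a loop $\gamma$ of $\delta_{\lambda_0}$-length $\ell<2\pi$. By \eqref{eq:metrics}, its $\delta_\lambda$-length is at most $\ell$ for all $\lambda\ge\lambda_0$.

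There is an admissible $\mu\ge\lambda_0$ such that $\gamma$ is $\ell$-contractible for $\delta_\mu$. If $k<1$, take $\mu=k$, for which $\Sigma$ is a round sphere. If $k\ge1$, choose a null-homotopy of $\gamma$ through loops of bounded length; one exists because $\Sigma$ is simply connected and locally $\CAT(1)$. By \eqref{eq:metrics}, these loops have length at most $\ell$ when $\mu$ is close to $1$.

Now let $\lambda_0\le\lambda<\mu$ with $\ell'=\ell(1-\lambda)/(1-\mu)<2\pi$. By \eqref{eq:metrics}, $\gamma$ is $\ell'$-contractible for $\delta_\lambda$. By Lemma \ref{lem:short}(1), it is then $\ell$-contractible for $\delta_\lambda$. Finitely many such steps lead from $\mu$ to $\lambda_0$. So $\Sigma_{\lambda_0}$ is $\CAT(1)$ by Lemma \ref{lem:short}(2), and its cone is $\CAT(0)$. This proves $(*)$ and Theorem \ref{thm:local}(1).

\subsection{Step 4: Fixed sets}

Let $k\ge1$, so that $(\Sigma,\delta_\lambda)$ is complete and $\CAT(1)$ for every $\lambda<1$. By \eqref{eq:metrics}, any compact subset of $\Sigma$ has diameter less than $\pi/2$ once $\lambda$ is close to $1$. It then has a unique circumcenter \cite[II.2.7]{BH}.

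Let $\Lambda\le\Aut X$. Geodesics of length less than $\pi$ are unique, so $\Sigma^\Lambda$ contains those that join its points. Hence every compact subset of $\Sigma^\Lambda$ can be coned off inside $\Sigma^\Lambda$, which is therefore empty or contractible. If $\Lambda$ is finite, it fixes the circumcenter of an orbit.

If $\Sigma^\Lambda$ were nonempty and compact, the scalar flow would preserve it and fix its circumcenter. But this flow has no fixed point in $\Sigma$, because it has none in $(V\setminus\{0\})/W$. In particular $\Sigma$ is noncompact, so $G(W)$ is infinite. This completes the proof of Theorem \ref{thm:local}. \qed

\section{The \texorpdfstring{$K(\pi,1)$}{K(pi,1)} conjecture}\label{sec:kpi1}

We return to an arbitrary labeled graph $\Gamma$. By Lemma \ref{lem:reduce} and Theorem \ref{thm:local}, for each spherical $T$ the cone $X(W_T)$ is $\CAT(0)$, and $G_{T'}\to G_T=G(W_T)$ is injective for $T'\subseteq T$.

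\subsection{The Deligne complex}

Let $R\subseteq\hat M$ be the preimage of $\mathcal T/W$. The quotient $\mathcal T/W$ is the union $Q$ of the faces of spherical type of the fundamental chamber. So $R$ is obtained from $G\times Q$ by identifying $(g,x)$ with $(g',x)$ when $x$ lies in the open face of type $T$ and $g^{-1}g'$ lies in the image of $G_T$.

\begin{lemma}\label{lem:real}
There is a $G$-equivariant deformation retraction of $\hat M$ onto $R$.
\end{lemma}

\begin{proof}
For $\tau>0$ the map $a+ib\mapsto a+i\tau b$ is a $W$-equivariant homeomorphism of $Z$. So these maps lift to an isotopy of $\hat M$ that is the identity at $\tau=1$. Let $x$ lie over $a+ib$, and let $U$ be the image in $Y$ of a small ball about $a$. For small $\tau$, the image of a neighborhood of $x$ stays in one component of the preimage of $U$. This component contains exactly one point over $a$. So the isotopy extends continuously to $\tau=0$.
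\end{proof}

For spherical $T$, let $\Delta_T$ be the spherical chamber of $W_T$. Let $\mathcal B_T$ be the piecewise spherical complex obtained from $G_T\times\Delta_T$ by the same identifications.

\begin{lemma}\label{lem:BT}
The complex $\mathcal B_T$ is $\CAT(1)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:real} to the subgraph on $T$. There $\hat M=X(W_T)$, and $R$ is the Euclidean cone over $\mathcal B_T$. The inclusion of this cone in $X(W_T)$ is $1$-Lipschitz. So is the retraction onto it, since wherever the real part lies in a given chamber, the retraction is locally the orthogonal projection $a+ib\mapsto a$. Hence the cone embeds isometrically in a $\CAT(0)$ space and is itself $\CAT(0)$.
\end{proof}

\begin{prop}\label{prop:global}
For each spherical $T$ the map $G_T\to G$ is injective. For each subgroup $\Lambda\le G$, the fixed set $\hat M^\Lambda$ is empty or contractible, and it is nonempty if $\Lambda$ is finite.
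\end{prop}

\begin{proof}
If $W$ is finite, then $\hat M^\Lambda$ is a cone. So assume that $W$ is infinite. We follow \cite[\S4]{CD}.

Let $\mathcal K$ be the geometric realization of the poset of spherical subsets, with Moussong's metric. It is a cone, and the groups $G_T$ form a simple complex of groups over it with direct limit $G$. The link of the vertex $T$ in $\mathcal K$ is the orthogonal join of $\Delta_T$ with the link of $T$ in the nerve of $W$. The latter is $\CAT(1)$ by Moussong's lemma \cite[Ch.~12 and App.~I]{Dav}. In the local development at $T$, the factor $\Delta_T$ is replaced by $\mathcal B_T$. So the link is $\CAT(1)$ by Lemma \ref{lem:BT}, and the complex of groups is nonpositively curved. By \cite[II.12.28]{BH} it is strictly developable, so the $G_T$ inject, and its development $\Phi$ is a complete $\CAT(0)$ space.

Embed $\mathcal K$ in $Q$ as the part of the barycentric subdivision of a cross-section of the chamber that is spanned by the faces of spherical type. Then $Q$ deformation retracts onto $\mathcal K$ with every point staying in its open face. Thus $R$, and hence $\hat M$, deformation retracts equivariantly onto $\Phi$. Fixed sets in $\Phi$ are convex, and finite groups have fixed points there.
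\end{proof}

In particular, near a point of type $T$, the space $\hat M$ is equivariantly homeomorphic to a neighborhood of the apex in $X(W_T)\times\C^{|S|-|T|}$. The stabilizer of the point is a conjugate of $G_T$.

\subsection{Removing the singular points}

For a space $F$, let $F_\lc$ be the open set of points at which $F$ is locally compact. We use a special case of McCord's theorem \cite[Theorem 6]{McC}: if $O$ is an open subset of $F$, and $F$ has a basis of contractible open sets $U$ with $U\cap O$ contractible, then $O\hookrightarrow F$ is a weak homotopy equivalence.

\begin{lemma}\label{lem:lc}
Let $X=X(W)$ for a labeled finite reflection group $W$, and let $\Lambda\le\Aut X$. Then $(X^\Lambda)_\lc$ is a contractible manifold.
\end{lemma}

\begin{proof}
We use induction on the number of mirrors. In the decomposition of Lemma \ref{lem:reduce}, choose one factor $X(W_i)$ from each $\Lambda$-orbit of factors, and let $\Lambda_i$ be its stabilizer. Then $X^\Lambda$ is homeomorphic to the product of a vector space with the cones $X(W_i)^{\Lambda_i}$. The operation $F\mapsto F_\lc$ commutes with finite products. So we may assume that $W$ is as in Theorem \ref{thm:local}.

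If $k<1$, then $X^\Lambda$ is a vector space. If $\Sigma^\Lambda$ is empty, then $X^\Lambda$ is a point. Otherwise $\Sigma^\Lambda$ is contractible and noncompact by Theorem \ref{thm:local}(3). Then the apex is not in $(X^\Lambda)_\lc$, and $F=X^\Lambda\setminus\{\text{apex}\}$ is contractible.

A small ball $U$ about a point of $F$ is a ball about the apex of $X(W_z)^\Lambda$, where $W_z$ has fewer mirrors than $W$. So $U$ is contractible, and $U_\lc$ is a contractible manifold by induction. McCord's theorem shows that the manifold $F_\lc=(X^\Lambda)_\lc$ is contractible.
\end{proof}

\begin{thm}\label{thm:fixed}
If $\Lambda\le G$ fixes a point of $\hat M$, then $(\hat M^\Lambda)_\lc$ is a contractible manifold.
\end{thm}

\begin{proof}
The set $\hat M^\Lambda$ is contractible by Proposition \ref{prop:global}, and it is locally modelled on the cones $X^\Lambda$ of Lemma \ref{lem:lc}. Apply that lemma and McCord's theorem.
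\end{proof}

Both main theorems are special cases of Theorem \ref{thm:fixed}.

\begin{proof}[Proof of Theorem \ref{thm:A} and Corollary \ref{cor:C}]
Let $x\in\hat M$ have type $T$, and decompose its local model by Lemma \ref{lem:reduce}. By Theorem \ref{thm:local}, the stabilizer of $x$ is finite exactly when $k(W_i)<1$ for all $i$. In that case the local model is $\C^{|S|}$ with a linear action of $G_T$. These charts are holomorphic on $M^\circ$, whose complement in each chart is a finite union of proper subspaces. By the Riemann extension theorem they make $M$ a complex manifold. The action on $M$ is proper, and the quotient is as stated.

Let $\Lambda\le G$ be finite. It has a fixed point in $\hat M$ by Proposition \ref{prop:global}. Suppose $x\in\hat M^\Lambda$ has a factor with $k(W_i)\ge1$. By Theorem \ref{thm:local}(3), the stabilizer of that factor in $\Lambda$ has a noncompact fixed set in its link. So $\hat M^\Lambda$ is not locally compact at $x$. Hence $(\hat M^\Lambda)_\lc=M^\Lambda$, which is contractible by Theorem \ref{thm:fixed}. The case $\Lambda=1$ shows that $M$ is contractible.

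In particular $M^\Lambda$ is nonempty, so $\Lambda$ lies in a conjugate of a finite $G_T$. The statement on rational cohomology holds for any smooth proper action on a contractible manifold.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Take all vertex labels to be $\infty$, so that $G=A$ and every factor of every local model has $k\ge1$. Let $L_T^\circ$ be the complement in the statement. It is connected, and it covers the stratum $Y_T\subseteq Y$ of points of type $T$. The preimage of $Y_T$ in $\hat M$ also covers $Y_T$. Let $F$ be a component of this preimage. The stabilizer is constant along $F$; call it $\Lambda$.

Near a point of $F$, the group $\Lambda\cong A_T$ fixes only the points of $F$, since the stabilizers of the other nearby points map to proper subgroups of $W_T$. So $F\subseteq(\hat M^\Lambda)_\lc$.

Conversely, let $x\in(\hat M^\Lambda)_\lc$. By Theorem \ref{thm:local}(3), $\Lambda$ fixes only the apex in each factor $X(W_i)$ of the local model at $x$. So all points of $\hat M^\Lambda$ near $x$ lie over the same stratum as $x$. Since $(\hat M^\Lambda)_\lc$ is connected, it equals $F$.

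By Theorem \ref{thm:fixed}, $F$ is contractible. Therefore $Y_T$ is aspherical, and so is its cover $L_T^\circ$.
\end{proof}

\end{document}
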